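\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\caR}{\mathcal{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Volume growth of quaternionic K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines the slowest possible volume growth of a complete quaternionic K\"ahler manifold with negative scalar curvature and infinite volume: in dimension $4n$, with Ricci curvature $-4(n+2)$, the optimal exponent is $2n+4$. The main tool is a sharpening of Corlette's Bochner formula for $p$-harmonic functions, where $p=(5n-6)/2$. It follows that every infinite quotient of a cocompact lattice in $Sp(n,1)$ keeps more than half of the growth exponent of the lattice.
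\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to find the sharp lower bound for the volume growth of quaternionic K\"ahler manifolds with negative scalar curvature. This class contains the quotients of the quaternionic hyperbolic space $\bbH H^n$, those of the other non-compact symmetric spaces of Wolf \cite{Wo}, and many manifolds which are not locally symmetric. The sharp upper bound was obtained by Kong, Li and Zhou in 2008.

Throughout, $M$ is a complete connected \emph{quaternionic K\"ahler manifold} of dimension $4n$, where $n\geq 2$. That is, its holonomy group lies in $Sp(n)Sp(1)$. Such a metric $g$ is Einstein. We assume that the scalar curvature is negative, and scale $g$ so that
\begin{equation}\label{normalization}
\Ric=-4(n+2)\,g.
\end{equation}
The sectional curvatures of $\bbH H^n$ then fill the interval $[-4,-1]$. For $A\subset M$, we write $|A|$ for the volume of $A$ and put
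$$
A_R:=\{z\in M\mid d(z,A)\leq R\}.
$$
The closed ball $\{o\}_R$ is denoted by $B(o,R)$.

\begin{thm}\label{thm-KLZ}\emph{(\cite{KLZ})}
A ball in $M$ has at most the volume of a ball of the same radius in $\bbH H^n$. In particular, $|B(o,R)|=O(e^{(4n+2)R})$.
\end{thm}

How slowly can the volume grow when $|M|=\infty$? For non-negative Ricci curvature the answer is linear growth, by a theorem of Calabi and Yau \cite{Ya}. Linear growth also occurs among real and complex hyperbolic manifolds, since some closed ones have infinite cyclic covers.

The quaternionic case is different. Kazhdan's property (T) forces the infinite-volume quotients of $\bbH H^n$ to have a spectral gap, and hence exponential growth; see Corlette \cite{Co90} and Leuzinger \cite{Le}. More generally, the Bochner formula of Corlette \cite{Co92} shows that the bottom $\lambda_0$ of the spectrum is at least $8n$ whenever $|M|=\infty$. By Brooks \cite{Br} and Li--Wang \cite{LW}, the growth exponent is at least $2\sqrt{\lambda_0}$. Thus
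\begin{equation}\label{old-bound}
|B(o,R)|\geq c\,e^{\sqrt{32n}\,R}\qquad (R\geq 1)
\end{equation}
for some $c>0$. To our knowledge, no exponent of larger order than $\sqrt n$ has been established, even for quotients of $\bbH H^n$. A better estimate of $\lambda_0$ cannot change this order, as Example \ref{exam-spectral} shows. Our main result gives the optimal exponent, which is linear in $n$.

\begin{thm}\label{thm-main}
There are constants $c,C>0$, depending only on $n$, such that the following hold for every non-empty compact set $A\subset M$ and every $R\geq 0$.
\begin{itemize}
\item[(a)] If $|M|=\infty$, then $|A_R|\geq c\,e^{(2n+4)R}\,|A|$.
\item[(b)] If $|M|<\infty$ and $|A_R|\leq |M|/2$, then $|A_R|\geq (2+R)^{-C}e^{(2n+4)R}\,|A|$.
\end{itemize}
Moreover, for every $n\geq 2$ there is a manifold $M$ of infinite volume with $|B(o,R)|=O(e^{(2n+4)R})$.
\end{thm}

Therefore the growth exponents of the manifolds of infinite volume lie in $[2n+4,\,4n+2]$, and both endpoints occur. Since $(2n+4)^2-32n=4(n-2)^2$, the theorem improves \eqref{old-bound} for every $n\geq 3$.

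The theorem applies to arbitrary subgroups of a lattice $\Gamma\subset Sp(n,1)$. Fix $o\in\bbH H^n$ and put $\Gamma_R=\{\gamma\in\Gamma\mid d(o,\gamma o)\leq R\}$. This set has $O(e^{(4n+2)R})$ elements.

\begin{cor}\label{cor-lattice}
Let $\Lambda$ be a subgroup of $\Gamma$.
\begin{itemize}
\item[(a)] If $\Gamma$ is cocompact and $\Lambda$ has infinite index, then $\Gamma_R$ meets at least $c\,e^{(2n+4)R}$ cosets $\Lambda\gamma$. Here $c>0$ depends only on $\Gamma$ and $o$.
\item[(b)] Let $\delta>0$. If $\Gamma$ is torsion-free and $\Lambda$ has finite index $N\geq 3$, then $\Gamma_R$ meets all but at most $\delta N$ cosets $\Lambda\gamma$ as soon as
$$
R\geq \frac{\log N}{2n+4}+C\log\log N .
$$
Here $C$ depends only on $\Gamma$, $o$ and $\delta$.
\end{itemize}
\end{cor}

In item (b), the ball $\Gamma_R$ need only have $N^{\kappa+o(1)}$ elements, with $\kappa=\frac{2n+1}{n+2}<2$. The value $\kappa=1$ is Sarnak's optimal lifting property, which is expected for congruence subgroups \cite{GK}. Our bound needs no congruence assumption. For other expansion properties of locally symmetric spaces, see the recent work of Fr\k{a}czyk and Lowe \cite{FL}.

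The manifolds attaining the exponent $2n+4$ are quotients of the symmetric space of $SO(n,4)$. We do not know whether this exponent is also optimal within the smaller class of quotients of $\bbH H^n$.

Our proof combines Corlette's formula with a second divergence formula, which involves the quaternionic line spanned by the gradient. Applied to a $p$-harmonic function with a suitable $p$, they give a sharp Poincar\'e inequality for its energy measure. The use of such divergence formulas to prove sharp geometric inequalities is familiar in non-negative Ricci curvature, see Agostiniani, Fogagnolo and Mazzieri \cite{AFM}. To pass from the Poincar\'e inequality to volume, we use the exponential weights of Agmon \cite{Ag} and Li--Wang \cite{LW}.

Section \ref{sec-pre} collects facts on $p$-harmonic functions, and Section \ref{sec-structure} derives the two divergence formulas. The Poincar\'e inequality is proved in Section \ref{sec-sharpen}, and the volume bounds in Section \ref{sec-growth}. Section \ref{sec-examples} contains the examples. An algebraic identity is checked in Section \ref{sec-appendix}.

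\section{Preliminaries}\label{sec-pre}

Our convention for the curvature is $\caR(U,V)=[\nabla_U,\nabla_V]-\nabla_{[U,V]}$. Endomorphisms carry the Hilbert--Schmidt norm, and $\{E_i\}$ is an orthonormal basis of the tangent space at the point under consideration.

\subsection{The classical Bochner formula}
For a smooth function $u$ on an open subset of $M$, we put
$$
\xi=\nabla u,\qquad r=|\xi|,\qquad H=\nabla\xi .
$$
Thus $H$ is the Hessian, viewed as a symmetric endomorphism. Where $r>0$, we put $e=\xi/r$, so that $\nabla r=He$. The Ricci identity reads
\begin{equation}\label{Ricci-id}
(\nabla_UH)V-(\nabla_VH)U=\caR(U,V)\xi .
\end{equation}
By \eqref{normalization} and \eqref{Ricci-id}, the vector field $X_0:=H\xi-(\tr H)\xi$ satisfies
\begin{equation}\label{div-X0}
\dv X_0=|H|^2-(\tr H)^2-4(n+2)r^2 .
\end{equation}

\subsection{Regularity of $p$-harmonic functions}
Let $p\geq 2$, and let $\Omega\subset M$ be open. A function $u\in W^{1,p}_{\rm loc}(\Omega)$ is \emph{$p$-harmonic} if $\dv(r^{p-2}\xi)=0$ weakly. Such a function is $C^1$ by \cite{To}. On the open set $\{r>0\}$ it is smooth by elliptic regularity, and there the equation says that
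\begin{equation}\label{p-harmonic}
\tr H=-(p-2)\la He,e\ra .
\end{equation}

To deal with the critical points, fix a smooth non-decreasing function $\chi$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put $\chi_\epsilon=\chi(r/\epsilon)$. The following fact is standard, and we include its short proof.

\begin{lemma}\label{lemma-Hessian}
If $u$ is $p$-harmonic on $\Omega$ and $\eta\in C_c^\infty(\Omega)$, then $\eta^2r^{p-2}|H|^2$ is integrable on $\{r>0\}$.
\end{lemma}

\begin{proof}
By \eqref{p-harmonic}, we have $|X_0|\leq (p-1)r|H|$ and
$$
\la\nabla r,X_0\ra=r\big(|He|^2+(p-2)\la He,e\ra^2\big)\geq 0 .
$$
Together with \eqref{div-X0}, this gives
$$
\dv(r^{p-2}X_0)=r^{p-2}\big(|H|^2+(p-2)|He|^2\big)-4(n+2)r^p .
$$
The field $\eta^2\chi_\epsilon r^{p-2}X_0$ is smooth with compact support. We integrate its divergence and drop the non-negative term containing $\nabla\chi_\epsilon$. After the Cauchy--Schwarz inequality, we get
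$$
\frac12\int\eta^2\chi_\epsilon r^{p-2}|H|^2\leq\int\big(4(n+2)\eta^2+2(p-1)^2|\nabla\eta|^2\big)r^p .
$$
Now let $\epsilon\to0$.
\end{proof}

\section{The structure of quaternionic K\"ahler manifolds}\label{sec-structure}

The holonomy assumption provides a parallel rank three subbundle of ${\rm End}(TM)$. It is locally spanned by skew-symmetric endomorphisms $J_1,J_2,J_3$ with
$$
J_a^2=-1,\qquad J_1J_2=-J_2J_1=J_3 .
$$
The indices $a,b$ always run over $1,2,3$. Two such frames differ by an $SO(3)$-valued function, and the vector fields defined below do not depend on the frame. When computing a divergence at a point, we choose the frame so that $\nabla J_a=0$ at that point.

\subsection{The curvature tensor}
By a theorem of Alekseevskii \cite{Al}, see also \cite{Sa}, one has $\caR=\caR_0+\caR_1$. Here
\begin{align*}
\caR_0(U,V)W={}&\la U,W\ra V-\la V,W\ra U\\
&+\sum_b\big(\la J_bU,W\ra J_bV-\la J_bV,W\ra J_bU+2\la J_bU,V\ra J_bW\big)
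\end{align*}
is the curvature tensor of $\bbH H^n$, while $\caR_1$ is a Ricci-flat algebraic curvature tensor such that each $\caR_1(U,V)$ commutes with each $J_a$. We need two well-known contractions, neither of which involves $\caR_1$.

\begin{lemma}\label{lemma-curv}
Let $e$ be a unit vector. Then
\begin{itemize}
\item[(a)] $\sum_i\la\caR(E_i,J_ae)e,J_aE_i\ra=4n$ for each $a$;
\item[(b)] $\sum_a\la\caR(e,J_ae)e,J_ae\ra=12$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), the five terms of $\caR_0$ contribute $1$, $0$, $1$, $4n$ and $-2$, in this order. The tensor $\caR_1$ contributes $-\sum_i\la\caR_1(E_i,J_ae)J_ae,E_i\ra=0$.

In (b), $\caR_0$ contributes $4$ for each $a$. Put $s_a=\la\caR_1(e,J_ae)e,J_ae\ra$. The expression $\la\caR_1(U,V)W,Z\ra$ is unchanged when some $J_a$ is applied to both $U$ and $V$, or to both $W$ and $Z$. Hence the inner product of the Bianchi identity
$$
\caR_1(e,J_1e)J_2e+\caR_1(J_1e,J_2e)e+\caR_1(J_2e,e)J_1e=0
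$$
with $J_3e$ gives $-s_1-s_3-s_2=0$.
\end{proof}

\subsection{Corlette's formula}
For a symmetric endomorphism $H$, put
$$
H^{+}:=\frac14\Big(H-\sum_aJ_aHJ_a\Big).
$$
This is the orthogonal projection of $H$ onto the symmetric endomorphisms commuting with all $J_a$. It has the same trace as $H$. The next lemma is the scalar case of the Bochner formula in \cite{Co92}.

\begin{lemma}\label{lemma-X1}
The vector field $X_1:=4H^{+}\xi-(\tr H)\xi$ satisfies
$$
\dv X_1=4|H^{+}|^2-(\tr H)^2+8(n-1)r^2 .
$$
\end{lemma}

\begin{proof}
We have $X_1=X_0-\sum_aJ_aHJ_a\xi$, and
$$
\dv(-J_aHJ_a\xi)=\sum_i\la(\nabla_{E_i}H)J_a\xi,J_aE_i\ra-\tr(J_aHJ_aH).
$$
Since $\nabla_{J_a\xi}H$ is symmetric, $\sum_i\la(\nabla_{J_a\xi}H)E_i,J_aE_i\ra=0$. By \eqref{Ricci-id} and Lemma \ref{lemma-curv}(a), the sum in the display is therefore $4nr^2$. It remains to add \eqref{div-X0} and to note that $|H|^2-\sum_a\tr(J_aHJ_aH)=4\tr(H^{+}H)=4|H^{+}|^2$.
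\end{proof}

\subsection{The quaternionic line of the gradient}
Put $\xi_a=J_a\xi$. The second formula has degree four in $u$.

\begin{lemma}\label{lemma-X2}
The vector field $X_2:=\sum_a\big(\la H\xi_a,\xi_a\ra\xi-\la H\xi,\xi_a\ra\xi_a\big)$ satisfies
$$
\dv X_2=12r^4+\sum_a\big(3\la H\xi_a,J_aH\xi\ra-|H\xi_a|^2+\la H\xi_a,\xi_a\ra\tr H\big).
$$
\end{lemma}

\begin{proof}
At the chosen point, $\nabla_V\xi_a=J_aHV$ and $\dv\xi_a=\tr(J_aH)=0$. Thus
\begin{align*}
\dv\big(\la H\xi_a,\xi_a\ra\xi\big)&=\la(\nabla_\xi H)\xi_a,\xi_a\ra+2\la H\xi_a,J_aH\xi\ra+\la H\xi_a,\xi_a\ra\tr H,\\
\dv\big(\la H\xi,\xi_a\ra\xi_a\big)&=\la(\nabla_{\xi_a}H)\xi,\xi_a\ra+|H\xi_a|^2-\la H\xi_a,J_aH\xi\ra .
\end{align*}
Subtract and sum over $a$. By \eqref{Ricci-id} and Lemma \ref{lemma-curv}(b), the terms containing $\nabla H$ add up to $\sum_a\la\caR(\xi,\xi_a)\xi,\xi_a\ra=12r^4$.
\end{proof}

\section{Sharpening Corlette's bound}\label{sec-sharpen}

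\begin{prop}\label{prop-previous}
The following hold.
\begin{itemize}
\item[(a)] The spectrum of $-\Delta$ on $L^2(M)$ lies in $\{0\}\cup[8n,\infty)$.
\item[(b)] Let $p\geq2$, and let $\Omega$ be a bounded open set with $|\Omega|\leq|M|/2$. Then
$\|\phi\|_p\leq\frac{p}{4\sqrt n}\|\nabla\phi\|_p$ for all $\phi\in W_0^{1,p}(\Omega)$.
\end{itemize}
\end{prop}

Item (a) is the known gap behind \eqref{old-bound}; compare \cite{Co90,Le}, and \cite{Ho} for closed manifolds. We need only its consequence (b), whose constant has no effect on our exponent.

\begin{proof}
Integrate Lemma \ref{lemma-X1} for $u\in C_c^\infty(M)$. Since $4|H^{+}|^2\geq(\tr H)^2/n$, we get $\|\Delta u\|_2^2\geq 8n\|\nabla u\|_2^2$. As $M$ is complete, $C_c^\infty(M)$ is a core for $\Delta$, see \cite{St}. Thus (a) follows from the spectral theorem.

The kernel of $\Delta$ is zero if $|M|=\infty$, and it consists of the constants otherwise. Let $\phi\in W^{1,2}_0(\Omega)$. By the Cauchy--Schwarz inequality, its projection to the kernel has squared norm at most $\|\phi\|_2^2/2$. Hence $\|\nabla\phi\|_2^2\geq4n\|\phi\|_2^2$. For $\phi\in C_c^\infty(\Omega)$, we apply this to $|\phi|^{p/2}$ and use H\"older's inequality. This gives (b) by density.
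\end{proof}

For the rest of the paper, we fix the numbers
\begin{equation}\label{constants}
\begin{gathered}
k=\frac{n-2}{2},\qquad m=n-1=2k+1,\qquad h=2n+4=4k+8,\\
p=\frac{5n-6}{2}=5k+2,\qquad q=p-1=5k+1,\qquad \nu=\frac{h}{2q}.
\end{gathered}
\end{equation}
Note that $k\geq0$ and $p\geq2$. The key step is the following pointwise inequality.

\begin{prop}\label{prop-pointwise}
Let $u$ be $p$-harmonic. On the set $\{r>0\}$, the vector field $Y:=r^{-2}X_1-k\,r^{-4}X_2$ satisfies
\begin{equation}\label{pointwise}
\dv(r^pY)\geq h\,r^p\Big(1+\frac{|Y|^2}{4q^2}\Big).
\end{equation}
\end{prop}

\begin{proof}
Put $L=H/r$ and $e_a=J_ae$. Let $W$ be the orthogonal complement of $e,e_1,e_2,e_3$. It has dimension $4m$, and it is stable under each $J_a$. Write
$$
Le=\lambda e+v+x,\qquad Le_a=v_ae+\sum_bB_{ab}e_b+y_a ,
$$
where $v=\sum_av_ae_a$, the matrix $(B_{ab})$ is symmetric, and $x,y_a\in W$. Let $w$ be the trace of the $W$-block of $L$, and put
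$$
T=\sum_aB_{aa},\qquad y=-\sum_aJ_ay_a .
$$
Then $\tr L=\lambda+T+w$, so that \eqref{p-harmonic} becomes
\begin{equation}\label{trace-eq}
\tr L=-(p-2)\lambda,\qquad T+w=-q\lambda .
\end{equation}
The symmetry of $(B_{ab})$ gives
\begin{equation}\label{sum-JL}
-\sum_aJ_aLe_a=Te-v+y .
\end{equation}
Consequently, $4L^{+}e=(\lambda+T)e+x+y$, and
$$
r^{-2}X_1=-we+x+y,\qquad r^{-4}X_2=Te-v .
$$
In particular,
\begin{equation}\label{norm-Y}
|Y|^2=(w+kT)^2+k^2|v|^2+|x+y|^2 .
\end{equation}

Let us first estimate $D_1:=r^{-p}\dv(r^{p-2}X_1)$. Since $\nabla r=rLe$, Lemma \ref{lemma-X1} gives
$$
D_1=4|L^{+}|^2-(\lambda+T+w)^2+8m+(p-2)\big(\la x,x+y\ra-\lambda w\big).
$$
We have $L^{+}e_a=J_aL^{+}e$, and the $W$-block of $L^{+}$ has trace $w$. Adding the squared norms of the blocks of $L^{+}$, we find that
$$
4|L^{+}|^2\geq(\lambda+T)^2+2|x+y|^2+\frac{w^2}{m}.
$$
By \eqref{trace-eq},
$$
(\lambda+T)^2-(\lambda+T+w)^2-(p-2)\lambda w=-w(p\lambda+2T+w)=-w(\lambda+T).
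$$
Since $p-2=5k$, it follows that
\begin{equation}\label{D1}
D_1\geq 8m+\frac{w^2}{m}-w(\lambda+T)+2|x+y|^2+5k\la x,x+y\ra .
\end{equation}

Next, consider $D_2:=r^{-p}\dv(r^{p-4}X_2)$. By Lemma \ref{lemma-X2},
$$
D_2=12+3\sum_a\la Le_a,J_aLe\ra-\sum_a|Le_a|^2+T\tr L+(p-4)(\lambda T-|v|^2).
$$
From \eqref{sum-JL} and the Cauchy--Schwarz inequality, we get
$$
\sum_a\la Le_a,J_aLe\ra=\lambda T-|v|^2+\la x,y\ra,\qquad
\sum_a|Le_a|^2\geq|v|^2+\frac{T^2+|y|^2}{3}.
$$
Using \eqref{trace-eq} again, we obtain
\begin{equation}\label{D2}
D_2\leq12+\lambda T-\frac{T^2}{3}-p|v|^2+3\la x,y\ra-\frac{|y|^2}{3}.
\end{equation}

Now $r^{-p}\dv(r^pY)=D_1-kD_2$ and $8m-12k=h$. We combine \eqref{D1} and \eqref{D2}, and substitute $\lambda=-(T+w)/q$. The result is
$$
D_1-kD_2\geq h+F+kp|v|^2+2|x+y|^2+k\Big(2|x|^2+\frac13|3x+y|^2\Big),
$$
where
\begin{equation}\label{def-F}
F=\frac{w^2}{m}-wT+\frac{kT^2}{3}+\frac{(w+T)(w+kT)}{q}.
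\end{equation}
For the values \eqref{constants}, this quadratic form is a sum of two squares:
\begin{equation}\label{squares}
F=\frac{k+2}{q^2}\,(w+kT)^2+\frac{k(11k+4)}{3mq^2}\,(3w-mT)^2 .
\end{equation}
The coefficients are compared in Section \ref{sec-appendix}. Finally,
$$
\frac{h}{4q^2}=\frac{k+2}{q^2}\leq2,\qquad kp\geq2k^2 .
$$
In view of \eqref{norm-Y}, this proves \eqref{pointwise}.
\end{proof}

Integration turns \eqref{pointwise} into a spectral gap for the energy measure of $u$.

\begin{prop}\label{prop-Poincare}
Let $u$ be $p$-harmonic on an open set $\Omega\subset M$. For every Lipschitz function $\eta$ with compact support in $\Omega$, one has
\begin{equation}\label{Poincare}
\nu^2\int\eta^2\,|\nabla u|^p\leq\int|\nabla\eta|^2\,|\nabla u|^p .
\end{equation}
\end{prop}

\begin{proof}
Since $r$ is continuous, we may assume that $\eta$ is smooth. The field $\eta^2\chi_\epsilon r^pY$ is then smooth with compact support, so its divergence has integral zero. We use \eqref{pointwise} and the inequality
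$$
\frac{h}{4q^2}\eta^2|Y|^2+2\eta\la\nabla\eta,Y\ra\geq-\frac{4q^2}{h}|\nabla\eta|^2 .
$$
They give
$$
\int\chi_\epsilon\Big(h\eta^2-\frac{4q^2}{h}|\nabla\eta|^2\Big)r^p\leq\int\eta^2r^p\,|\nabla\chi_\epsilon|\,|Y| .
$$
Both $|Y|$ and $|\nabla\chi_\epsilon|$ are bounded by a multiple of $|H|/r$, uniformly in $\epsilon$. Moreover, $\nabla\chi_\epsilon$ vanishes outside $\{\epsilon\leq r\leq2\epsilon\}$. By Lemma \ref{lemma-Hessian} and dominated convergence, the right side tends to zero with $\epsilon$. The limit is \eqref{Poincare}.
\end{proof}

\section{Volume growth of quaternionic K\"ahler manifolds}\label{sec-growth}

We now prove the two lower bounds of Theorem \ref{thm-main}, and then Corollary \ref{cor-lattice}. Consider a potential with its source in $A$. Its energy decays exponentially away from $A$, while its flux is conserved. Both can hold only if the volume grows.

\subsection{Manifolds of infinite volume}
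Theorem \ref{thm-main}(a) is the case $|M|=\infty$ of the following lemma.

\begin{lemma}\label{lemma-growth}
There is $c\in(0,1)$, depending only on $n$, with the following property. If $A$ is a non-empty compact set, $R\geq0$ and $|A_{2R}|\leq|M|/2$, then $|A_R|\geq c\,e^{hR}|A|$.
\end{lemma}

\begin{proof}
Taking $c\leq e^{-2h}$, we may assume that $R\geq2$ and $|A|>0$. Below, $C_1$ and $C_2$ depend only on $n$. Put $\rho=d(\cdot,A)$ and $\Omega=\{\rho<2R\}$. By Proposition \ref{prop-previous}(b), the convex functional
$$
\phi\longmapsto\frac1p\int_\Omega|\nabla\phi|^p-\int_A\phi
$$
is coercive on $W_0^{1,p}(\Omega)$. Its minimizer $u$ satisfies
\begin{equation}\label{EL}
\int_\Omega r^{p-2}\la\nabla u,\nabla\phi\ra=\int_A\phi\qquad\big(\phi\in W_0^{1,p}(\Omega)\big).
\end{equation}
Taking $\phi=u$, we get
$$
\|\nabla u\|_p^p\leq|A|^{q/p}\|u\|_p\leq\frac{p}{4\sqrt n}\,|A|^{q/p}\|\nabla u\|_p .
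$$
Hence
\begin{equation}\label{energy}
\int_\Omega r^p\leq C_1|A| .
\end{equation}

By \eqref{EL}, $u$ is $p$-harmonic on $\Omega\setminus A$. On this set, define
$$
\sigma=\min\{\rho,\,2R-\rho,\,R-1\},\qquad \eta=e^{\nu\sigma}\min\{1,(2\sigma-1)_+\}.
$$
Then $\eta$ is Lipschitz with compact support in $\Omega\setminus A$. The following hold almost everywhere:
\begin{itemize}
\item[$\bullet$] $|\nabla\eta|\leq(2+\nu)e^{\nu}$ where $\sigma<1$;
\item[$\bullet$] $|\nabla\eta|\leq\nu\eta$ where $\sigma\geq1$;
\item[$\bullet$] $\eta=e^{\nu(R-1)}$ and $\nabla\eta=0$ on the shell $S:=\{R-1<\rho<R\}$.
\end{itemize}
Therefore Proposition \ref{prop-Poincare} gives
$$
\nu^2e^{2\nu(R-1)}\int_Sr^p\leq(2+\nu)^2e^{2\nu}\int_\Omega r^p .
$$
By \eqref{energy}, we conclude that $\int_Sr^p\leq C_2e^{-2\nu R}|A|$.

Now take $\phi=\min\{1,(R-\rho)_+\}$ in \eqref{EL}. This function is $1$ on $A$. Its gradient has length at most $1$ on $S$, and vanishes almost everywhere outside $S$. By H\"older's inequality,
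$$
|A|\leq\int_Sr^{q}\leq\big(C_2e^{-2\nu R}|A|\big)^{q/p}\,|S|^{1/p}.
$$
Since $p-q=1$ and $2\nu q=h$, it follows that $|A_R|\geq|S|\geq C_2^{-q}e^{hR}|A|$.
\end{proof}

\subsection{Manifolds of finite volume}
In this case the hypothesis of Lemma \ref{lemma-growth} is a restriction, and we apply the lemma repeatedly.

\begin{proof}[Proof of Theorem \ref{thm-main}(b)]
Since $M$ is complete, each $A_s$ is compact and $(A_s)_t=A_{s+t}$. Put $t_j=(1-2^{-j})R$. Then $t_j+2(t_{j+1}-t_j)=R$. Thus Lemma \ref{lemma-growth} applies to the set $A_{t_j}$ and the radius $t_{j+1}-t_j$. By induction,
$$
|A_R|\geq|A_{t_j}|\geq c^{\,j}e^{ht_j}|A|\qquad(j\geq0).
$$
Choose $j=\lceil\log_2(2+R)\rceil$. Then $t_j\geq R-1$, and $c^{\,j}e^{-h}\geq(2+R)^{-C}$ for some $C$ depending only on $n$.
\end{proof}

\begin{cor}\label{cor-distance}
Suppose that $|M|<\infty$. For compact sets $A,A'$ of positive volume,
$$
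d(A,A')\leq\Psi\Big(\frac{|M|}{|A|}\Big)+\Psi\Big(\frac{|M|}{|A'|}\Big),
\qquad \Psi(s):=\frac{\log s}{2n+4}+C'\log\log(3s),
$$
where $C'$ depends only on $n$.
\end{cor}

\begin{proof}
Put $s=|M|/|A|$. If $|A_R|\leq|M|/2$, then $hR\leq\log s+C\log(2+R)$ by Theorem \ref{thm-main}(b). This first gives $R=O(\log(3s))$, and then $R<\Psi(s)$ when $C'$ is large. Hence $|A_{\Psi(s)}|>|M|/2$. The same holds for $A'$, so the two neighborhoods meet.
\end{proof}

\subsection{Subgroups of lattices in $Sp(n,1)$}
When $\Gamma$ is torsion-free, the above results apply to $M=\Lambda\backslash\bbH H^n$.

\begin{proof}[Proof of Corollary \ref{cor-lattice}]
For (a), we may assume that $\Gamma$ is torsion-free. Indeed, Selberg's lemma gives a torsion-free subgroup $\Gamma'$ of finite index, and distinct cosets of $\Lambda\cap\Gamma'$ in $\Gamma'$ lie in distinct cosets of $\Lambda$. Choose a fundamental domain $P\subset B(o,d)$ for $\Gamma$. The ball of radius $R-d$ about the image of $o$ in $M$ is covered by the images of the sets $\gamma P$ with $\gamma\in\Gamma_R$. So its volume is at most $|P|$ times the number of cosets meeting $\Gamma_R$. Since $|M|=\infty$, item (a) follows from Theorem \ref{thm-main}(a), applied to the image of a fixed small ball about $o$.

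For (b), choose $\epsilon>0$ such that the balls $B(\gamma o,\epsilon)$, $\gamma\in\Gamma$, are disjoint. Their images in $M$ are $N$ disjoint balls, one for each coset. Each has volume $\beta|M|/N$, where $\beta>0$ does not depend on $\Lambda$. Let $A$ be the ball of the trivial coset, and let $A'$ be the union of the balls of the cosets missing $\Gamma_R$. If there are more than $\delta N$ such cosets, then Corollary \ref{cor-distance} gives
$$
R-2\epsilon\leq d(A,A')\leq\Psi(N/\beta)+\Psi\big(1/(\delta\beta)\big).
$$
This contradicts the assumption on $R$ when $C$ is large.
\end{proof}

\section{Examples}\label{sec-examples}

The first example proves the last assertion of Theorem \ref{thm-main}.

\begin{example}\label{exam-sharp}
Let $G=SO_0(n,4)$ and $X=G/(SO(n)\times SO(4))$. This is a quaternionic K\"ahler symmetric space of dimension $4n$, and $G$ preserves its quaternionic structure \cite{Wo}. We scale the metric as in \eqref{normalization}.

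Consider the stabilizer in $G$ of an isotropic line. Its identity component is
$$
U\rtimes\big(\exp(\bbR Z)\times G'\big),\qquad U\cong\bbR^{n+2},\quad G'=SO_0(n-1,3).
$$
Here $G'$ acts on $U$ by the standard representation. The element $Z$ is a unit vector in the tangent space $\mathfrak p$ at the base point. The operator ${\rm ad}\,Z$ has the eigenvalue $\alpha>0$ on the Lie algebra of $U$, the eigenvalue $-\alpha$ on the opposite nilradical, and no other non-zero eigenvalue. On $\mathfrak p$, the Ricci tensor is $-\frac12$ times the Killing form. Thus
$$
4(n+2)=-\Ric(Z,Z)=\tfrac12\tr({\rm ad}\,Z)^2=(n+2)\alpha^2,
$$
and $\alpha=2$.

Let $X'\subset X$ be the symmetric space of $G'$. The map $(v,t,z)\mapsto v\exp(tZ)z$ identifies $U\times\bbR\times X'$ with $X$. In these horospherical coordinates, $t$ is a Busemann function, so $|\nabla t|=1$. The Riemannian measure is a constant multiple of
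$$
e^{-2(n+2)t}\,dv\,dt\,dz,
$$
because both measures are invariant under the transitive group displayed above.

By the theorem of Borel and Harish-Chandra \cite{BHC} and Selberg's lemma, $G'$ has a torsion-free lattice $\Gamma'$ consisting of integral matrices. The group $\Lambda=\bbZ^{n+2}\rtimes\Gamma'$ is discrete and torsion-free, and it preserves $t$. Put $M=\Lambda\backslash X$. Since $\Lambda\backslash(U\times X')$ has finite measure, there is a constant $0<V<\infty$ such that
$$
|\{t\geq-s\}|=Ve^{(2n+4)s}\qquad(s\in\bbR)
$$
in $M$. Hence $|M|=\infty$. If $t(o)=0$, then $|B(o,R)|\leq Ve^{(2n+4)R}$ for all $R$.
\hfill\qed
\end{example}

\begin{rmk}
The constant $\nu$ in Proposition \ref{prop-Poincare} is optimal as well. With a larger constant, the proof of Lemma \ref{lemma-growth} would contradict Example \ref{exam-sharp}.
\end{rmk}

The second example shows that the exponent $2n+4$ cannot be read off from the bottom of the spectrum.

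\begin{example}\label{exam-spectral}
Let $\Lambda$ be a torsion-free cocompact lattice in $Sp(n-1,1)\subset Sp(n,1)$. Then $M=\Lambda\backslash\bbH H^n$ has infinite volume, and the critical exponent of $\Lambda$ is $\delta_\Lambda=4n-2$. By \cite{Co90},
$$
\lambda_0(M)=\delta_\Lambda(4n+2-\delta_\Lambda)=16n-8 .
$$
Therefore no general lower bound for $\lambda_0$ can yield, through the inequality of Brooks, an exponent above $4\sqrt{4n-2}$. This is less than $2n+4$ for every $n\geq11$.
\hfill\qed
\end{example}

\section{Appendix}\label{sec-appendix}

We verify the identity \eqref{squares}. Recall that $m=2k+1$ and $q=5k+1$. Expanding \eqref{def-F}, one finds the following coefficients for the quadratic form $q^2F-(k+2)(w+kT)^2$.

\begin{center}
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{lcc}
Monomial & Coefficient & Simplified \\
\hline
$w^2$ & $q^2/m+q-(k+2)$ & $3k(11k+4)/m$ \\
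$wT$ & $-q^2+q(k+1)-2k(k+2)$ & $-2k(11k+4)$ \\
$T^2$ & $kq^2/3+kq-k^2(k+2)$ & $mk(11k+4)/3$
\end{tabular}
\end{center}

\noindent The last column lists the coefficients of $\frac{k(11k+4)}{3m}(3w-mT)^2$, as required.

\begin{thebibliography}{99}

\bibitem{Ag} S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Mathematical Notes \textbf{29}, Princeton University Press, 1982.

\bibitem{AFM} V.~Agostiniani, M.~Fogagnolo, L.~Mazzieri, \emph{Minkowski inequalities via nonlinear potential theory}, Arch. Ration. Mech. Anal. \textbf{244} (2022), 51--85.

\bibitem{Al} D.~V.~Alekseevskii, \emph{Riemannian spaces with exceptional holonomy groups}, Funct. Anal. Appl. \textbf{2} (1968), 97--105.

\bibitem{BHC} A.~Borel, Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. \textbf{75} (1962), 485--535.

\bibitem{Br} R.~Brooks, \emph{A relation between growth and the spectrum of the Laplacian}, Math. Z. \textbf{178} (1981), 501--508.

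\bibitem{Co90} K.~Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent. Math. \textbf{102} (1990), 521--541.

\bibitem{Co92} K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. \textbf{135} (1992), 165--182.

\bibitem{FL} M.~Fr\k{a}czyk, B.~Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, arXiv:2412.01510 and arXiv:2609.40200.

\bibitem{GK} K.~Golubev, A.~Kamber, \emph{On Sarnak's density conjecture and its applications}, Forum Math. Sigma \textbf{11} (2023), e48.

\bibitem{Ho} Y.~Homma, \emph{Estimating the eigenvalues on quaternionic K\"ahler manifolds}, Internat. J. Math. \textbf{17} (2006), 665--691.

\bibitem{KLZ} S.~Kong, P.~Li, D.~Zhou, \emph{Spectrum of the Laplacian on quaternionic K\"ahler manifolds}, J. Differential Geom. \textbf{78} (2008), 295--332.

\bibitem{Le} E.~Leuzinger, \emph{Kazhdan's property (T), $L^2$-spectrum and isoperimetric inequalities for locally symmetric spaces}, Comment. Math. Helv. \textbf{78} (2003), 116--133.

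\bibitem{LW} P.~Li, J.~Wang, \emph{Complete manifolds with positive spectrum}, J. Differential Geom. \textbf{58} (2001), 501--534.

\bibitem{Sa} S.~Salamon, \emph{Quaternionic K\"ahler manifolds}, Invent. Math. \textbf{67} (1982), 143--171.

\bibitem{St} R.~S.~Strichartz, \emph{Analysis of the Laplacian on the complete Riemannian manifold}, J. Funct. Anal. \textbf{52} (1983), 48--79.

\bibitem{To} P.~Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984), 126--150.

\bibitem{Wo} J.~A.~Wolf, \emph{Complex homogeneous contact manifolds and quaternionic symmetric spaces}, J. Math. Mech. \textbf{14} (1965), 1033--1047.

\bibitem{Ya} S.-T.~Yau, \emph{Some function-theoretic properties of complete Riemannian manifold and their applications to geometry}, Indiana Univ. Math. J. \textbf{25} (1976), 659--670.

\end{thebibliography}

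\end{document}
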